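\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\numberwithin{equation}{section}

\title[Corners and attraction to solitary waves]{On corners radiating
  nonlinear waves and global attraction to solitary waves for the
  Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results for the Klein--Gordon equation in $\R^n$,
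$n=2,3$, with a compactly supported potential and a compactly
supported, $U(1)$-invariant polynomial nonlinearity, cubic if $n=3$.
The support of the nonlinearity is assumed to have one corner or edge
at some point of which the cosine of the opening angle is
transcendental. This holds for almost every polygon and for every edge
along which the angle varies. The first result is that every solution
bounded in the energy space splits into a free wave, a solitary wave
whose parameters may depend on time, and a remainder that tends to zero
in $\dot H^1$ and in local energy. This gives the global attraction to
the set of solitary waves conjectured by Komech, for explicit equations
whose nonlinearity acts at every point of a region. No smallness,
symmetry, spectral or Fermi golden rule hypothesis is made. The second
result is that the solitary waves are the only solutions that do not
radiate. In particular there are no breathers. The proofs adapt the
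quantitative corner scattering argument of Bl{\aa}sten and Liu, with
the size of a wave replaced by its highest time frequency.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the large-time behaviour of waves that interact
with a bounded piece of nonlinear material. Let $n\in\{2,3\}$ and let
$a_0,\dots,a_p$ be real, bounded, compactly supported functions on
$\R^n$. The material is described by
\begin{equation}\label{eq:F}
  F(x,u)=\sum_{k=0}^p a_k(x)\abs{u}^{2k}u .
\end{equation}
Here $a_0$ is a linear potential, which may have any number of bound
states.

\subsection*{Wave model}
Given $m>0$, we consider complex-valued solutions of
\begin{equation}\label{eq:KG}
  \partial_t^2u-\Delta u+m^2u+F(x,u)=0 .
\end{equation}
They conserve the energy
\begin{equation}\label{eq:energy}
  \int_{\R^n}\Big(\abs{\partial_tu}^2+\abs{\nabla u}^2+m^2\abs u^2
  +\sum_{k=0}^p\frac{a_k}{k+1}\abs u^{2k+2}\Big)dx .
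\end{equation}
Solutions of the form $e^{i\omega t}\phi(x)$ are called \emph{solitary
waves}. The model example is
\begin{equation}\label{eq:example}
  \partial_t^2u-\Delta u+m^2u+\chi_P(x)\big(\abs u^2-\lambda\big)u=0,
\end{equation}
where $P$ is a bounded domain and $\lambda\in\R$. All its finite energy
solutions are global and bounded in $H^1\times L^2$. If $\lambda$ is
large, minimising the action gives a non-zero solitary wave for every
$\omega\in(-m,m)$.

\subsection*{Problem statements}
Komech \cite{Ko} conjectured that for generic $U(1)$-invariant
Hamiltonian equations every finite energy solution approaches a
solitary wave locally in space. This is a form of the soliton
resolution conjecture. We study two questions that it raises. Is every
bounded solution of \eqref{eq:KG} attracted to the set of solitary
waves? Can a solution other than a solitary wave oscillate forever
without radiating? Any answer has to use the nonlinearity, because in
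the linear case every superposition of bound states persists.

\subsection*{Global attraction}
Attraction to the set of solitary waves was proved by A.~I.~Komech and
A.~A.~Komech for the one-dimensional Klein--Gordon field coupled to one
or several nonlinear oscillators \cite{KK07,KK10} and for a mean field
interaction \cite{KK09}. Kopylova \cite{Kop} treated a point
nonlinearity in $\R^3$. In these models the nonlinear term depends on
finitely many scalar functions of time. Radiation confines the limiting
time spectrum of those functions to a compact set, and the Titchmarsh
convolution theorem then reduces it to a point.

A nonlinearity acting at a continuum of points is a known obstacle to
this method; see the open questions in \cite{KKop}. Comech \cite{Co}
showed for a class of such nonlinearities that solutions with compact
time spectrum are solitary waves. However, radiation gives this
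compactness only in the region where the equation is linear. Another
line of work \cite{T07,T08,So} splits large solutions into a free wave
and a localised or weakly localised part, but does not identify the
latter as a solitary wave.

In Theorem~\ref{thm:attraction} we prove global attraction for
\eqref{eq:KG} under a condition near one boundary point of the support
of the nonlinearity. The condition can be checked by inspection, and in
three dimensions it holds on open sets of shapes. We know of no earlier
explicit Klein--Gordon equation with a pointwise nonlinearity on an open
set, and with non-trivial solitary waves, for which all finite energy
solutions were shown to be attracted to the solitary waves. As in the
works above, the attraction is to the \emph{set} of solitary waves. We
do not prove that the frequency converges.

\subsection*{Radiation damping and breathers}
For small solutions, the mechanism by which a nonlinearity destroys
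linear oscillations was analysed by Sigal \cite{Si}, Soffer and
Weinstein \cite{SW}, and Bambusi and Cuccagna \cite{BC}. See
\cite{CDKP} for a recent result and further references. This theory
assumes spectral conditions and the non-vanishing of resonant
coefficients, known as the Fermi golden rule.
Theorem~\ref{thm:rigidity} and Corollary~\ref{cor} show that for a
localised nonlinearity a corner can replace these assumptions, at every
amplitude. Unlike \cite{SW}, we obtain no rate of decay.

\subsection*{On the role of corner scattering}
That corners scatter every time-harmonic wave was discovered in
\cite{BPS} and extended in \cite{PSV,EH,SS}; see the survey \cite{CV}.
Bl{\aa}sten \cite{B} showed that non-radiating sources vanish at
corners. Our starting point is the quantitative argument of Bl{\aa}sten
and Liu \cite{BL}. They carry a bound from the far field to a vertex by
a Rellich type theorem. They then show that this exterior bound controls
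the Laplace transform, over the tangent cone, of the leading Taylor term
of the source. A lower bound for the transform and the choice of a free
parameter finish their proof.

We use the same three steps, but the quantity that we bound is the
highest time frequency of the wave. The exterior field does not vanish
in our problem and its leading term is not known in advance. This is
why an estimate is needed, and a vanishing theorem is not enough. We
read off the Laplace transform from the logarithmic terms of a corner
expansion, in the spirit of Kondrat'ev \cite{Kon} and Elschner and Hu
\cite{EH}. The new ingredients are the spectral estimate of
Section~\ref{sect:spectrum} and a non-vanishing result for products of
harmonic polynomials, Lemma~\ref{lem:angle}.

\subsection*{Layout}
Sections~\ref{sect:notation} and~\ref{sect:results} contain the
definitions and the theorems, and Section~\ref{sect:ideas} outlines the
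argument. Section~\ref{sect:limit} reduces the first theorem to the
second. Analyticity in time is shown in Section~\ref{sect:analytic},
and the corner is analysed in Sections~\ref{sect:expansion}
and~\ref{sect:spectrum}. The proofs are completed in
Section~\ref{sect:proofs}, except for the lemma on the opening angle,
which is proved in the appendix.

\section{Notation}\label{sect:notation}

\begin{enumerate}
\item $B_R=B(0,R)$ is a ball containing the supports of all the $a_k$,
  and $\Omega$ is the unbounded component of
  $\R^n\setminus\bigcup_{k\ge1}\supp a_k$.
\item $\Box=\partial_t^2-\Delta$, $\Lambda=(m^2-\Delta)^{1/2}$ and
  $\E=H^1(\R^n)\times L^2(\R^n)$. We use the norms
  \[
  \norm{(u,v)}_\E^2=\norm{\Lambda u}_2^2+\norm v_2^2,\qquad
  \norm{(u,v)}_{\dot\E}^2=\norm{\nabla u}_2^2
  +\norm{\nabla\Lambda^{-1}v}_2^2 .
  \]
  Convergence in \emph{local energy} means convergence in
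  $H^1(B)\times L^2(B)$ for every ball $B$.
\item $S(t)$ is the unitary group on $\E$ of the equation
  $(\Box+m^2)u=0$.
\item A \emph{solution} is a distributional solution of \eqref{eq:KG}
  such that $\Psi=(u,\partial_tu)$ is continuous in time with values in
  $\E$. It is \emph{bounded} if $\sup_t\norm{\Psi(t)}_\E<\infty$.
\item If $f$ is a bounded function of $t\in\R$ with values in a Banach
  space, $\spec f$ is the support of the distribution
  $\hat f(\omega)=\int e^{-i\omega t}f(t)\,dt$, and
  \[
  \tau(f)=\sup\spec f\in[-\infty,\infty].
  \]
\item $\mathcal H_j$ is the span of $e^{\pm ij\theta}$ in
  $L^2(\mathbb S^1)$, and $\Pi_j$ is the orthogonal projection onto it.
\item $C_b^\infty$ denotes smooth functions that are bounded together
  with each of their derivatives.
\end{enumerate}

\begin{definition}[Admissible nonlinearity]
The function \eqref{eq:F} is \emph{admissible} if the $a_k$ are real,
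bounded and compactly supported, with $p\ge1$ in 2D and $p=1$ in 3D.
\end{definition}

In this case $F:H^1\to L^2$ is Lipschitz on bounded sets, so
\eqref{eq:KG} is locally well-posed in $\E$.

\begin{definition}[Admissible corner]\label{def:corner}
Let $D\subset\R^2$ be an open disc centred at $0$. Let $J$ be an open
interval in 3D and a single point in 2D. Let $\mathfrak P$ be the
quadrant $\{y_1,y_2\ge0\}$ or the closure of its complement. We say that
$F$ has a \emph{corner} if there are an integer $\nu\ge0$ and $C^\infty$
coordinates $(y,z)\in D\times J$ on an open subset of $\R^n$ in which
\begin{enumerate}
\item $(D\setminus\mathfrak P)\times J$ is contained in $\Omega$,
\item $a_0=\chi_{\mathfrak P}(y)b_0+b$ and
  $a_k=\chi_{\mathfrak P}(y)(y_1y_2)^\nu b_k$ for $k\ge1$, where
  $b,b_0,\dots,b_p$ are smooth,
\item $b_p(0,z)\ne0$ for $z\in J$.
\end{enumerate}
Let $\alpha(z)\in(0,2\pi)$ be the Euclidean opening angle of
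$\mathfrak P\times J$ at $(0,z)$, which is the dihedral angle in 3D. The
corner is \emph{admissible} if $\cos\alpha(z)$ is transcendental for at
least one $z\in J$.
\end{definition}

\begin{definition}[Solitary state]
A \emph{solitary state} is a pair $(\phi,i\omega\phi)\in\E$, with
$\omega\in[-m,m]$, such that $e^{i\omega t}\phi$ solves \eqref{eq:KG}.
We allow $\phi=0$.
\end{definition}

\begin{definition}[Non-radiating solution]
A bounded solution $\beta$ defined for all $t\in\R$ is
\emph{non-radiating} if, for some $R$ as above, its restriction to
$\{\abs x>R\}$ has spectrum in $[-m,m]$.
\end{definition}

We have $\tau(f+g)\le\max(\tau(f),\tau(g))$ and
$\tau(\bar f)=-\inf\spec f$. Neither $\partial_t$ nor a bounded linear
operator independent of $t$ increases $\tau$. If $f$ and $g$ have
compact spectra and values in a Banach algebra, then
$\tau(fg)\le\tau(f)+\tau(g)$. We also use three classical results.

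\smallskip\noindent
\emph{Titchmarsh's theorem} \cite[Theorem 4.3.3]{H1}. If
$f,g:\R\to\C$ are bounded and have compact spectra, then
\begin{equation}\label{eq:Titch}
  \tau(fg)=\tau(f)+\tau(g).
\end{equation}

\smallskip\noindent
\emph{Strong unique continuation} \cite{Ar}, \cite[Section 17.2]{H3}.
Let $Z\in H^2_{loc}$ satisfy $\abs{\Delta Z}\le C\abs Z$ in a connected
open subset of a Euclidean space. If $Z$ vanishes to infinite order at a
point, then $Z=0$. Here $Z$ may be vector-valued, since the Carleman
estimate is applied to each component.

\smallskip\noindent
\emph{Strichartz's estimate} \cite{KT}. In 3D the norm of $u$ in
$L^8((0,1)\times\R^3)$ is at most
$C\norm{\Psi(0)}_\E+C\int_0^1\norm{\Box u}_2\,dt$. By this in 3D, and by
Sobolev embedding in 2D, every bounded solution satisfies
\begin{equation}\label{eq:8p}
  \sup_t\,\norm u_{L^{8p}((t,t+1)\times\R^n)}<\infty .
\end{equation}

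\section{Statement of the results}\label{sect:results}

Throughout the section $F$ is admissible and has an admissible corner.

\begin{theorem}\label{thm:attraction}
Let $u$ be a bounded solution of \eqref{eq:KG} for $t\ge0$ and let
$\Psi=(u,\partial_tu)$. Then there are $\Psi_+\in\E$ and a family of
solitary states $\Phi(t)$, bounded in $\E$, such that
\begin{equation}\label{eq:resolution}
  \norm{\Psi(t)-S(t)\Psi_+-\Phi(t)}_{\dot\E}\to0
  \qquad\text{as }t\to\infty .
\end{equation}
Moreover $\Psi(t)-\Phi(t)\to0$ in local energy.
\end{theorem}

\begin{theorem}\label{thm:rigidity}
Every non-radiating solution of \eqref{eq:KG} has the form
$e^{i\omega t}\phi(x)$ with $\omega\in[-m,m]$.
\end{theorem}

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}
\item A solution for which $\Psi:\R\to\E$ is periodic, quasi-periodic or
  almost periodic is a solitary wave.
\item Suppose that $a_k\ge0$ for $k\ge1$ and that
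  $-\Delta+m^2+a_0\ge c>0$. Then every real-valued solution is global
  and tends to zero in local energy, and \eqref{eq:resolution} holds
  with $\Phi=0$.
\end{enumerate}
\end{corollary}

For instance, Theorem~\ref{thm:attraction} applies to all finite energy
solutions of \eqref{eq:example}, for all $m$ and $\lambda$, if $P$ is a
convex polygon or polyhedron with one angle or dihedral angle outside a
fixed countable set. An angle of one radian will do, by Lindemann's
theorem. In 3D a corner is admissible whenever $\alpha(z)$ is not
constant. Hence $P$ may be the obliquely cut cylinder
\[
  \{x_1^2+x_2^2<1,\ -2<x_3<x_1\},
\]
or its image under any smooth diffeomorphism that is $C^1$-close to the
identity. Taking $\nu$ large gives examples whose coefficients have any
prescribed finite smoothness. Away from the corner the coefficients
need no regularity.

\section{Idea of the proofs}\label{sect:ideas}

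Time translates of a bounded solution converge along subsequences to
solutions $\beta$ defined for all times. Only a finite amount of energy
can be radiated, so $\beta$ has no far field at frequencies
$\abs\omega>m$. A Rellich type argument removes those frequencies from
all of $\Omega$, up to the corner. Inside the material the spectrum of
$\beta$ could still be unbounded.

At the corner we expand $\beta$ in terms
$r^j(\log r)^q\beta_{jq}(\theta,t)$. A source $r^df(\theta)$ supported
in the sector $0<\theta<\alpha$ creates a logarithmic term, visible from
outside, unless $\Pi_{d+2}f=0$. This projection is the Laplace transform
used in \cite{BPS,BL}. Indeed, if $\alpha<\pi$ and $\rho\in\C^2$ is
given by $\rho\cdot y=-re^{\pm i(\theta-\alpha/2)}$, then
$\rho\cdot\rho=0$ and
\[
  \int e^{\rho\cdot y}r^df(\theta)\,dy
  =(d+1)!\int_0^\alpha f(\theta)e^{\mp i(d+2)(\theta-\alpha/2)}d\theta .
\]

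One would like to say that the nonlinearity widens the spectrum of the
leading term, and that the corner radiates the new frequencies. The
lowest Taylor term does not serve for this. It may have a single
frequency, or a spectrum so narrow that the new frequencies stay in
$[-m,m]$. We therefore rank the terms by the weight
\[
  \tau(\beta_{jq})-\sigma\big(j-q/\sqrt2\big),
\]
where $\sigma>0$ is free. Suppose that the exterior coefficients contain
two different frequencies. Then $\sigma$ can be chosen so that a
nonlinear interaction lowers the weight, but by less than a logarithm
raises it. The first property makes the terms of highest weight
harmonic to leading order. The second forces their interaction to create
no logarithm. Lemma~\ref{lem:angle} shows that this is impossible at an
admissible angle.

It follows that $(\partial_t-i\omega)\beta$ vanishes to infinite order
at a point of the corner, for some $\omega$. Since $\beta$ is analytic
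in time, we may pass to imaginary time and use elliptic unique
continuation.

\section{From large times to non-radiating solutions}\label{sect:limit}

The corner is not used in this section or in the next one.

\subsection*{Limit trajectories}
Limit trajectories are used as in \cite{KK07}. The strong convergence
below comes from Tao's double Duhamel argument \cite{T07}.

Let $\psi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to
$1$ on $[2,\infty)$. For $0<\delta\le1$ let $Q_\delta$ be the Fourier
multiplier $\psi(\abs\xi/\delta)$. Then
\begin{equation}\label{eq:low}
  \norm{(1-Q_\delta)\Xi}_{\dot\E}\le C\delta\norm\Xi_\E,\qquad
  \norm{Q_\delta\Xi}_\E\le C_\delta\norm\Xi_{\dot\E}.
\end{equation}
For $f,g\in L^2$ supported in $B_R$ we have
\begin{equation}\label{eq:kernel}
  \abs{\langle Q_\delta S(t)(0,f),Q_\delta(0,g)\rangle_\E}
  \le C_\delta(1+\abs t)^{-3}\norm f_2\norm g_2 .
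\end{equation}
To see this, note that the inner product is
$\langle Q_\delta^2\cos(t\Lambda)f,g\rangle$. The kernel of this operator
is a sum of oscillatory integrals with phases
$x\cdot\xi\pm t(m^2+\abs\xi^2)^{1/2}$. For $\abs x\le2R$,
$\abs\xi\ge\delta$ and large $\abs t$, their radial derivatives have
size at least $c_\delta\abs t$. Each radial integration by parts thus
gains a factor $C_\delta(\abs t\abs\xi)^{-1}$.

Let $\E_0\subset\E$ be the dense subspace of pairs with Fourier
transforms in $C_0^\infty(\R^n\setminus\{0\})$. By the same argument,
$S(t)\Xi$ decays rapidly in local energy if $\Xi\in\E_0$. Hence for
every $\Xi\in\E$ we have $S(t)\Xi\to0$ as $\abs t\to\infty$, both weakly
and in local energy.

\begin{proposition}\label{prop:limit}
Let $u$ be a bounded solution for $t\ge0$. There is $\Psi_+\in\E$ with
the following property. Every sequence $t_j\to\infty$ has a subsequence
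for which there is a bounded solution $\beta$ on $\R$ such that, with
$\mathbf B=(\beta,\partial_t\beta)$,
\[
  \Psi(t_j+s)\rightharpoonup\mathbf B(s)\ \text{ for all }s\in\R,
  \qquad
  \norm{\Psi(t_j)-S(t_j)\Psi_+-\mathbf B(0)}_{\dot\E}\to0 .
\]
\end{proposition}

\begin{proof}
Put $\mathbf F(t)=(0,F(\cdot,u(t)))$. It is bounded in $\E$ and
supported in $B_R$, and
\[
  S(-t)\Psi(t)=\Psi(0)-\int_0^tS(-s)\mathbf F(s)\,ds .
\]
The left side is bounded. Testing against $\E_0$ shows that it has a
weak limit $\Psi_+$. For $\Upsilon(t)=\Psi(t)-S(t)\Psi_+$ we get
\begin{align}
  \Upsilon(t)&=S(t)(\Psi(0)-\Psi_+)-\int_0^tS(s)\mathbf F(t-s)\,ds,
  \label{eq:past}\\
  \Upsilon(t)&=\int_0^\infty S(-s')\mathbf F(t+s')\,ds',
  \label{eq:future}
\end{align}
where the last integral converges weakly.

The functions $\Psi(t_j+\cdot)$ are uniformly bounded in $\E$ and
uniformly Lipschitz in $L^2\times H^{-1}$. Along a subsequence they
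converge weakly at each time to some $\mathbf B=(\beta,\partial_t\beta)$,
and $u(t_j+\cdot)\to\beta$ in $L^2_{loc}(\R^{n+1})$. By \eqref{eq:8p}
the convergence holds in $L^{4p+2}_{loc}$. Hence
$\mathbf F(t_j+\cdot)\to\mathbf F_\beta:=(0,F(\cdot,\beta))$ in
$L^2_{loc}(\R;\E)$. Passing to the limit in Duhamel's formula shows that
$\beta$ is a bounded solution. Also
$\Upsilon_j:=\Upsilon(t_j)\rightharpoonup\mathbf B(0)$. Testing
\eqref{eq:future} against $\E_0$ gives
$\mathbf B(0)=\int_0^\infty S(-s')\mathbf F_\beta(s')\,ds'$. This
integral converges weakly, because its partial integrals are bounded.

Now insert \eqref{eq:past} in the first slot of the following inner
product, and the two integrals over the future in the second. By
\eqref{eq:kernel},
\begin{align*}
  \abs{\langle Q_\delta\Upsilon_j,
    Q_\delta(\Upsilon_j-\mathbf B(0))\rangle_\E}
  &\le\abs{\langle Q_\delta^2(\Psi(0)-\Psi_+),
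    S(-t_j)(\Upsilon_j-\mathbf B(0))\rangle_\E}\\
  &\quad+C_\delta\int_0^\infty
  \frac{\norm{\mathbf F(t_j+s')-\mathbf F_\beta(s')}_\E}{(1+s')^2}\,ds' .
\end{align*}
The first term tends to zero since $S(-t_j)\Upsilon_j$ and
$S(-t_j)\mathbf B(0)$ tend weakly to zero. So does the second, since its
numerator is bounded and tends to zero in $L^2_{loc}$. Therefore
$Q_\delta\Upsilon_j\to Q_\delta\mathbf B(0)$ in $\E$ for every $\delta$,
and \eqref{eq:low} finishes the proof.
\end{proof}

\subsection*{Rellich's theorem in the time domain}
As in the far-field to near-field estimate of \cite{BL}, we separate
variables outside $B_R$. To each spherical harmonic we apply the
absolute continuity argument of \cite{KK07}. Let $\mathcal F$ be the set
of functions $\varphi(t)$ with
$\hat\varphi\in C_0^\infty(\R\setminus[-m,m])$. A bounded function $f$
has spectrum in $[-m,m]$ if and only if $\varphi*f=0$ for all
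$\varphi\in\mathcal F$.

\begin{proposition}\label{prop:Rellich}
The solutions $\beta$ of Proposition~\ref{prop:limit} are non-radiating.
\end{proposition}

\begin{proof}
Let $u_0$ be the free solution with the same initial data as $u$. Set
$v=u-u_0$ for $t\ge0$ and $v=0$ for $t<0$. Then $v$ is bounded in $L^2$,
and $(\Box+m^2)v=0$ for $\abs x>R$ and all $t$. Plancherel's theorem
gives
\begin{equation}\label{eq:Planch}
  \int_\R\norm{\hat v(\omega-i\epsilon)}_2^2\,d\omega\le C/\epsilon,
  \qquad 0<\epsilon\le1 .
\end{equation}
For $\abs x>R$ the function $\hat v(\omega-i\epsilon)$ is a square
integrable solution of $(\Delta+\zeta^2)\hat v=0$, where
$\zeta^2=(\omega-i\epsilon)^2-m^2$ and $\Im\zeta>0$. Its component along
a normalised spherical harmonic $Y$ of degree $l$ is therefore
\[
  c(\omega,\epsilon)\,r^{1-n/2}H^{(1)}_{l+(n-2)/2}(\zeta r),\qquad r>R.
\]
Let $\omega$ range over a compact interval $I$ disjoint from $[-m,m]$.
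Then $\abs\zeta$ is bounded above and below and $\Im\zeta\le C\epsilon$.
The large argument asymptotics of the Hankel function give
\[
  \int_R^\infty\abs{H^{(1)}_{l+(n-2)/2}(\zeta r)}^2r\,dr\ge c_0/\epsilon
\]
with $c_0=c_0(l,I)>0$. By \eqref{eq:Planch}, $c(\cdot,\epsilon)$ is
bounded in $L^2(I)$ as $\epsilon\to0$.

Take $\eta\in C_0^\infty(R,\infty)$ and put
$g(t)=\langle v(t),\eta(r)Y\rangle$. We have shown that
$\hat g(\cdot-i\epsilon)$ is bounded in $L^2(I)$. Hence $\hat g$ is
locally square integrable outside $[-m,m]$. For $\varphi\in\mathcal F$,
the Riemann--Lebesgue lemma gives $(\varphi*g)(t)\to0$ as $t\to\infty$.
On the other hand $g(t_j+s)\to\langle\beta(s),\eta Y\rangle$ boundedly.
So $\langle\varphi*\beta,\eta Y\rangle=0$ for all $\eta$ and $Y$.
\end{proof}

\begin{lemma}\label{lem:Omega}
If $\beta$ is non-radiating, then $\beta|_\Omega$ has spectrum in
$[-m,m]$.
\end{lemma}

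\begin{proof}
For $\varphi\in\mathcal F$ the function $v=\varphi*\beta$ is entire in
$t$ with values in $H^1$. It solves $(\Box+m^2+a_0)v=0$ in $\Omega$.
Thus $V(x,s)=v(x,is)$ solves $(\Delta+\partial_s^2)V=(m^2+a_0)V$ in the
connected set $\Omega\times\R$, and it vanishes for $\abs x>R$. Unique
continuation gives $V=0$, and so $v=0$ in $\Omega$.
\end{proof}

\section{Analyticity in time}\label{sect:analytic}

Time analyticity of trajectories on an attractor goes back to Hale and
Raugel \cite{HR}. Joly and Laurent \cite{JL} combined it with unique
continuation for nonlinear waves. In our setting there is a short direct
proof.

\begin{lemma}\label{lem:Morawetz}
Let $v$ be supported in $\overline B_{R+2}\times\R$, with
$(v,\partial_tv)\in L^\infty(\R;\E)$ and $\Box v\in L^\infty(\R;L^2)$.
Then
\[
  \sup_t\norm{(v,\partial_tv)}_\E
  \le C\sup_t\int_t^{t+1}\norm{\Box v}_2\,ds .
\]
\end{lemma}

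\begin{proof}
Let $A$ be the supremum on the right. Put
$e(t)^2=\norm{\partial_tv}_2^2+\norm{\nabla v}_2^2$ and $e_*=\sup e$.
By the energy inequality, $e$ varies by at most $TA$ on an interval of
integer length $T$. The Morawetz multiplier
$\mathcal Dv=x\cdot\nabla v+\frac{n-1}2v$ satisfies
$\norm{\mathcal Dv}_2\le Ce$ by Poincar\'e's inequality, and
\[
  \frac d{dt}\Re\langle\partial_tv,\mathcal Dv\rangle
  =-\frac12e^2+\Re\langle\Box v,\mathcal Dv\rangle .
\]
This identity is justified by mollifying in $x$. It shows that every
interval of length $T$ contains a time at which
$e^2\le Ce_*^2/T+CAe_*$. Hence
$e_*^2\le2T^2A^2+2Ce_*^2/T+2CAe_*$. Choose $T\ge4C$.
\end{proof}

\begin{proposition}\label{prop:analytic}
Let $\beta$ be non-radiating and let $B$ be a ball. Then $\beta|_B$
extends to a bounded holomorphic function of $t$ in a strip
$\abs{\Im t}<2\delta$, with values in $H^2(B)$.
\end{proposition}

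\begin{proof}
Increase $R$ so that $B\subset B_R$. Let $\chi\in C_0^\infty(B_{R+2})$
equal $1$ on $B_{R+1}$ and put $w=\chi\beta$. Then
\begin{equation}\label{eq:w}
  \Box w=-m^2w-F(x,w)-g,\qquad
  g=2\nabla\chi\cdot\nabla\beta+\beta\Delta\chi .
\end{equation}
The function $g$ is bounded in $L^2$ and has spectrum in $[-m,m]$.
Bernstein's inequality gives $\norm{\partial_t^kg(t)}_2\le Cm^k$.

Let $\mathcal X$ be the space of functions $v$ supported in
$\overline B_{R+2}\times\R$ with
$\partial_t^jv\in L^\infty(\R;H^{2-j})$ for $j=0,1,2$. Since
$H^2\subset L^\infty$ and $H^1\subset L^4$, it is a Banach algebra. We
scale its norm to be submultiplicative.

We first show that $w\in\mathcal X$. The difference quotients
$w^h=(w(\cdot+h)-w)/h$ in time are bounded in $L^\infty(\R;L^2)$,
uniformly in $h$. By \eqref{eq:w},
\[
  \abs{\Box w^h}\le
  C\big(1+\abs w^{2p}+\abs{w(\cdot+h)}^{2p}\big)\abs{w^h}+\abs{g^h}.
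\]
Lemma~\ref{lem:Morawetz}, H\"older's inequality and \eqref{eq:8p} give
\[
  \sup_t\norm{(w^h,\partial_tw^h)}_\E\le C+C\sup_t\norm{w^h}_4 .
\]
The last term is absorbed using
$\norm{w^h}_4\le\epsilon\norm{w^h}_{H^1}+C_\epsilon\norm{w^h}_2$. So
$(\partial_tw,\partial_t^2w)$ is bounded in $\E$. Then $\Delta w$ is
bounded in $L^2$ by \eqref{eq:w}, and $w\in\mathcal X$.

Next, if $v\in\mathcal X$ and the right side below is finite, then
$\partial_tv\in\mathcal X$ and
\begin{equation}\label{eq:gain}
  \norm{\partial_tv}_{\mathcal X}
  \le C\sum_{j=0}^2\norm{\partial_t^j\Box v}_{L^\infty(\R;L^2)} .
\end{equation}
Indeed, Lemma~\ref{lem:Morawetz} applied to the difference quotients of
$\partial_tv$ bounds $(\partial_t^2v,\partial_t^3v)$ in $\E$, and
$\Delta\partial_tv=\partial_t^3v-\partial_t\Box v$. Apply
\eqref{eq:gain} successively to $v=\partial_t^kw$. We obtain, with $C$
independent of $k$,
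\[
  \norm{\partial_t^{k+1}w}_{\mathcal X}\le
  C\sum_{l=0}^p\norm{\partial_t^k(w^{l+1}\bar w^l)}_{\mathcal X}+Cm^k .
\]
Let $\eta$ solve $\eta'=C\sum_{l=0}^p\eta^{2l+1}+Ce^{mt}$ with
$\eta(0)=\norm w_{\mathcal X}$. Leibniz's rule and induction give
$\norm{\partial_t^kw}_{\mathcal X}\le\eta^{(k)}(0)$. As $\eta$ is
analytic near $0$, this is at most $A^{k+1}k!$ for some $A$.
\end{proof}

\section{Expansion at the corner}\label{sect:expansion}

From now on $\beta$ is non-radiating and $F$ has an admissible corner.
In 2D all references to $z$ can be ignored. We shrink $D$ and $J$ so
that the chart and the coefficients extend smoothly past their closures.
If $\alpha$ is not constant, we also arrange that it is strictly
monotone on $J$. In 3D, $\cos\alpha(z)$ is then transcendental for all
but countably many $z\in J$.

Let $g^{ab}$ be the inverse Euclidean metric in the coordinates $(y,z)$
and put
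\[
  L_z=\sum_{a,b=1}^2g^{ab}(0,z)\partial_{y_a}\partial_{y_b}.
\]
Equation \eqref{eq:KG} becomes
\begin{equation}\label{eq:chart}
  L_z\beta=\mathcal L\beta+F(\cdot,\beta),\qquad
  \mathcal L=\partial_t^2+m^2-\Delta_x+L_z .
\end{equation}
The coefficients of $\mathcal L$ are real, smooth and independent of
$t$, and those of $\partial_{y_a}\partial_{y_b}$ vanish at $y=0$. So
$\mathcal L$ lowers the order of vanishing in $y$ by at most one.

Choose matrices $A(z)$, smooth in $z$, such that $L_z$ is the Laplacian
in the variable $A(z)y$. Let $(r,\theta)$ be polar coordinates for
$A(z)y$, and put
\[
  \ell=\ell(y,z)=\log r .
\]
After a rotation $\mathfrak P$ is the sector $0\le\theta\le\alpha(z)$,
and $y_1y_2$ is a non-zero multiple of
$r^2\sin\theta\sin(\alpha(z)-\theta)$. We have
\begin{equation}\label{eq:polar}
  L_z\big(r^j\ell^qf(\theta)\big)=r^{j-2}\Big(\ell^q(f''+j^2f)
  +2jq\,\ell^{q-1}f+q(q-1)\ell^{q-2}f\Big).
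\end{equation}

We use two scales of Hilbert spaces, neither of which depends on $z$.
The space $T^j_k$ consists of the functions in
$H^k_{loc}(\R^2\setminus\{0\})$ that are positively homogeneous of degree
$j$ in $y$. The space $V_k^s$ consists of the functions on
$D\setminus\{0\}$ with
$\abs y^{\abs\iota-s-1}\partial_y^\iota v\in L^2(D)$ for all
multi-indices $\abs\iota\le k$. Sobolev embedding on dyadic annuli gives
$\abs{v(y)}\le C\abs y^s\norm v_{V_2^s}$. Also
$\ell^qT_k^j\subset V_k^s$ if $s<j$.

\begin{lemma}\label{lem:solve}
The following problems have bounded linear solution operators that
depend smoothly on $z$.
\begin{enumerate}
\item Given $G\in V_0^{s-2}$, where $s\notin\mathbb Z$, find $v\in V_2^s$
  with $L_zv=G$ away from $y=0$.
\item Given $G_0,\dots,G_{j-1}\in T_0^{j-2}$, where $j\ge2$, find
  $v_0,\dots,v_j\in T_2^j$ with $L_z\sum\ell^qv_q=\sum\ell^qG_q$ away
  from $y=0$.
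\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend $G$ by zero and work with the corresponding spaces on
$\R^2\setminus\{0\}$. In the variables $(\ell,\theta)$ the operator
$r^{2-s}L_zr^s$ is the Fourier multiplier $(s+i\xi)^2-k^2$, with
$\xi\in\R$ and $k\in\mathbb Z$. Its modulus is comparable to
$1+\xi^2+k^2$. So $L_z$ is a smooth family of isomorphisms.

(2) Restrict $v_j$ to be a harmonic polynomial $r^jH(\theta)$ with
$H\in\mathcal H_j$. By \eqref{eq:polar}, $L_z$ then induces a map
\[
  \mathcal B(z):(v_0,\dots,v_{j-1},H)\mapsto(G_0,\dots,G_{j-1}),
\]
which is a smooth family of bounded operators between fixed Hilbert
spaces. Each $\mathcal B(z)$ is onto. To see this, solve downwards in $q$
using \eqref{eq:polar}. On $\mathcal H_j^\perp$ one inverts
$\partial_\theta^2+j^2$, and on $\mathcal H_j$ one uses the term
$2jq\,\ell^{q-1}f$. The operator
$\mathcal B^*(\mathcal B\mathcal B^*)^{-1}$ is a smooth right inverse.
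\end{proof}

Let $\Gamma=\{(j,q)\in\mathbb Z^2:0\le q\le j\}$.

\begin{proposition}\label{prop:expansion}
There are $\beta_{jq}\in C_b^\infty(J\times\R;T_2^j)$, $(j,q)\in\Gamma$,
such that for every $N\ge0$, on a disc $D$ that may depend on $N$,
\begin{equation}\label{eq:expansion}
  \beta-\sum_{j\le N}\sum_{q\le j}\ell^q\beta_{jq}
  \in C_b^\infty\big(J\times\R;V_2^{N+1/2}\big).
\end{equation}
The series $\sum\ell^q\beta_{jq}$ solves \eqref{eq:chart} formally, the
coefficients of the equation being expanded by Taylor's formula in $y$.
For $y\notin\mathfrak P$ each $\beta_{jq}(y,z,\cdot)$ has spectrum in
$[-m,m]$.
\end{proposition}

\begin{proof}
We first claim that every $\partial_z^a\partial_t^b\beta$ is bounded in
$H^2_{loc}$ of the chart, uniformly in $t$. For $a=0$ this follows from
Proposition~\ref{prop:analytic}. Assume it up to order $a$, for all $b$,
and apply $\partial_z^{a+1}\partial_t^b$ to
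$\Delta_x\beta=\partial_t^2\beta+m^2\beta+F$. The right side is then
bounded in $L^2_{loc}$, since $H^2_{loc}$ is an algebra and all
$z$-derivatives of the $a_k$ are locally bounded. The commutator with
$\Delta_x$ consists of second order operators applied to
$\partial_z^{a'}\partial_t^b\beta$ with $a'\le a$. Interior elliptic
regularity proves the claim. Hence
$\beta\in C_b^\infty(J\times\R;H^2(D))$. By Sobolev embedding,
\eqref{eq:expansion} holds for $N=0$ with $\beta_{00}=\beta|_{y=0}$.

Let $N\ge1$ and insert the expansion of order $N-1$ into the right side
of \eqref{eq:chart}. The operator $\mathcal L$ maps the remainder into
$V_0^{N-3/2}$. It maps $\ell^q\beta_{jq}$ to terms of degree at least
$j-1$ in which the power of $\ell$ is at most $q$. No negative degree
occurs, as $\beta_{00}$ does not depend on $y$. In the expansion of $F$
the power of $\ell$ is at most the degree. Therefore
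\[
  L_z\beta=\sum_{j=2}^N\sum_{q\le j-1}\ell^qG_{jq}+G,\qquad
  G_{jq}\in T_0^{j-2},\quad G\in V_0^{N-3/2},
\]
all terms being $C_b^\infty$ in $(z,t)$. Solve for each of these terms
by Lemma~\ref{lem:solve}, with $s=N+1/2$, and subtract the solutions
from $\beta$. The difference is bounded and $L_z$-harmonic in the
punctured disc, hence in the disc. By interior estimates it is
$C_b^\infty$ in all variables on a smaller disc. Its Taylor polynomial
of degree $N$ in $y$ completes an expansion of order $N$.

An expansion in the functions $r^j\ell^q$ along a ray is unique. So the
terms of degree less than $N$ are those found before. The formal
equation holds by construction. Finally, convolve \eqref{eq:expansion}
in time with $\varphi\in\mathcal F$. By Lemma~\ref{lem:Omega} we have
$\varphi*\beta=0$ for $y\notin\mathfrak P$, and uniqueness gives
$\varphi*\beta_{jq}=0$ there.
\end{proof}

\section{From the exterior spectrum to a single frequency}
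\label{sect:spectrum}

The following lemma takes the place of the lower bound for the Laplace
transform in \cite{BL}. It is proved in the appendix. Put
\[
  \Theta_\alpha(\theta)=\chi_{(0,\alpha)}(\theta)
  \big(\sin\theta\sin(\alpha-\theta)\big)^\nu ,
\]
and for $H\in\mathcal H_N$ and $K\in\mathcal H_M$ define
\begin{align*}
  I_1(H,K)&=\Pi_{2\nu+2+(p+1)N+pM}\big(\Theta_\alpha H^{p+1}K^p\big),\\
  I_2(H,K)&=\Pi_{2\nu+2+pN+(p+1)M}\big(\Theta_\alpha H^pK^{p+1}\big).
\end{align*}

\begin{lemma}\label{lem:angle}
Let $\cos\alpha$ be transcendental, $p\ge1$ and $\nu,N,M\ge0$. If
$H\in\mathcal H_N$ and $K\in\mathcal H_M$ are non-zero, then $I_1(H,K)$
and $I_2(H,K)$ are not both zero.
\end{lemma}

Titchmarsh's theorem turns this into a lower bound for spectra.

\begin{corollary}\label{cor:lower}
Let $\cos\alpha$ be transcendental. Let $H:\R\to\mathcal H_N$ and
$K:\R\to\mathcal H_M$ be bounded, with compact non-empty spectra. Then
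the inequalities
\begin{equation}\label{eq:drop}
\begin{aligned}
  \tau\big(I_1(H,K)\big)&<(p+1)\tau(H)+p\,\tau(K),\\
  \tau\big(I_2(H,K)\big)&<p\,\tau(H)+(p+1)\tau(K)
\end{aligned}
\end{equation}
cannot both hold.
\end{corollary}

\begin{proof}
By \eqref{eq:Titch}, the bounded scalar functions with compact spectrum
form an integral domain, and $\tau(f/g)=\tau(f)-\tau(g)$ extends $\tau$
to its field of fractions. In that field $\{\tau\le0\}$ is a ring with
maximal ideal $\{\tau<0\}$. The quotient is a field
$\mathbb K\supset\C$.

Write $H$ and $K$ in fixed bases. Divide each by one of its coordinates
with the largest $\tau$. All coordinates now have $\tau\le0$, and one
coordinate of each equals $1$. The components of $I_1$ and $I_2$ are
polynomials over $\C$, homogeneous in $H$ and in $K$ separately. If
\eqref{eq:drop} holds, they vanish at the images of the normalised
coordinates in $\mathbb K$. So the system $I_1=I_2=0$, with those two
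coordinates equal to $1$, has a solution over $\mathbb K$. By the
Nullstellensatz it has one over $\C$, contrary to
Lemma~\ref{lem:angle}.
\end{proof}

\subsection*{Choice of a point on the edge}
Let $f$ be one of the countably many functions $\beta_\gamma$,
$\bar\beta_\gamma$, $\gamma\in\Gamma$. The sets
$\{z:\tau(f(z,\cdot))\le c\}$ are closed, so $\tau(f(z,\cdot))$ is lower
semicontinuous in $z$; compare \cite{Co}. Its points of continuity form
a residual subset of $J$. We fix a common point of continuity $z_0$ at
which $\cos\alpha(z_0)$ is transcendental, and write
$\alpha=\alpha(z_0)$. If $c>\tau(f(z_0,\cdot))$, then $f(z,\cdot)$ has
spectrum in $(-\infty,c]$ for all $z$ near $z_0$. Hence
\begin{equation}\label{eq:dz}
  \tau\big(\partial_z^a\partial_t^bf(z_0,\cdot)\big)
  \le\tau\big(f(z_0,\cdot)\big)\qquad\text{for all }a,b\ge0 .
\end{equation}

From here on the coefficients and their derivatives are evaluated at
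$z=z_0$ and $r=1$. They are functions of $t$ with values in the algebra
$H^2(\mathbb S^1)$. We put $\beta_\gamma=0$ for $\gamma\notin\Gamma$.
Let $e_\gamma$ and $\tilde e_\gamma$ be the values of $\tau$ on the
restrictions of $\beta_\gamma$ and $\bar\beta_\gamma$ to the exterior
arc $\alpha<\theta<2\pi$. By Proposition~\ref{prop:expansion},
\begin{equation}\label{eq:ext}
  e_\gamma\le m,\qquad\tilde e_\gamma\le m .
\end{equation}

\subsection*{Propagation of spectral bounds into the sector}
For $\gamma=(j,q)$ let $R_\gamma=(\partial_\theta^2+j^2)\beta_\gamma$.
Then
\begin{equation}\label{eq:ODE}
  \tau(\beta_\gamma)\le\max\big(e_\gamma,\tau(R_\gamma)\big),\quad
  \tau\big((1-\Pi_j)\beta_\gamma\big)\le\tau(R_\gamma),\quad
  \Pi_jR_\gamma=0 .
\end{equation}
The first inequality follows by variation of constants in $\theta$,
starting from a point of the exterior arc. The other two statements hold
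because $\partial_\theta^2+j^2$ vanishes on $\mathcal H_j$ and is
invertible on $\mathcal H_j^\perp$.

By \eqref{eq:polar} and the formal equation, $R_\gamma$ is a finite sum
of terms of three kinds:
\begin{enumerate}
\item[(i)] constant multiples of $\beta_{j,q+1}$ and $\beta_{j,q+2}$;
\item[(ii)] bounded operators $H^2(\mathbb S^1)\to L^2(\mathbb S^1)$,
  independent of $t$, applied to $\partial_z^a\partial_t^b\beta_{j'q'}$
  with $j'\le j-1$ and $q'\ge q$;
\item[(iii)] products
  $a_{k\mu}\beta_{\gamma_0}\cdots\beta_{\gamma_k}
  \bar\beta_{\gamma'_1}\cdots\bar\beta_{\gamma'_k}$ with $1\le k\le p$,
  $\mu\ge2\nu$ and
  \[
  (\mu+2,0)+\gamma_0+\dots+\gamma_k+\gamma_1'+\dots+\gamma_k'=\gamma .
  \]
\end{enumerate}
The terms (ii) come from $\mathcal L$ and $a_0$. In (iii), $a_{k\mu}$ is
the Taylor term of $a_k$ of degree $\mu$. In particular $a_{p,2\nu}$ is
a non-zero multiple of $\Theta_\alpha$. Complex conjugation gives the
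same statements with $\beta$ and $\bar\beta$ interchanged.

Put $\kappa=1/\sqrt2$ and $d(j,q)=j-\kappa q$. The function $d$ is
additive and injective, and $d(j,q)\ge(1-\kappa)j$ on $\Gamma$.

\begin{lemma}\label{lem:propagate}
Let $\sigma\ge0$ and $W,\tilde W\in\R$ satisfy
\[
  W+\tilde W\ge0,\qquad
  \varepsilon:=(2\nu+2)\sigma-p(W+\tilde W)\ge0 .
\]
Put $c_\gamma=W+\sigma d(\gamma)$ and
$\tilde c_\gamma=\tilde W+\sigma d(\gamma)$. Assume that
$e_\gamma\le c_\gamma$ and $\tilde e_\gamma\le\tilde c_\gamma$ for all
$\gamma\in\Gamma$. Then for all $\gamma\in\Gamma$
\[
  \tau(\beta_\gamma)\le c_\gamma,\qquad
  \tau(\bar\beta_\gamma)\le\tilde c_\gamma .
\]
Moreover the terms \textup{(i)} and \textup{(ii)} of $R_\gamma$ have
$\tau\le c_\gamma-\kappa\sigma$, and the terms \textup{(iii)} have
\begin{equation}\label{eq:product}
  \tau\le\sum_{l=0}^kc_{\gamma_l}+\sum_{l=1}^k\tilde c_{\gamma'_l}
  =c_\gamma+k(W+\tilde W)-(\mu+2)\sigma\le c_\gamma-\varepsilon .
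\end{equation}
The same holds for $\bar R_\gamma$ with $c$ and $\tilde c$ interchanged.
\end{lemma}

\begin{proof}
Use induction upwards in $j$ and, for fixed $j$, downwards in $q$,
treating $\beta_\gamma$ and $\bar\beta_\gamma$ together. Every
coefficient in $R_\gamma$ comes earlier in this order. It therefore
satisfies both bounds, and in particular has compact spectrum. The terms
(i) have $\tau\le c_\gamma-\kappa\sigma$. By \eqref{eq:dz} the terms
(ii) have $\tau\le c_\gamma-\sigma$. Subadditivity of $\tau$ on products
and additivity of $d$ give \eqref{eq:product}. Thus
$\tau(R_\gamma)\le c_\gamma$, and \eqref{eq:ODE} gives
$\tau(\beta_\gamma)\le c_\gamma$. The conjugate is treated in the same
way.
\end{proof}

\subsection*{Choice of the parameter}

\begin{proposition}\label{prop:single}
Let $x_0$ be the point $(y,z)=(0,z_0)$. There is $\omega\in[-m,m]$ such
that for every $N$
\begin{equation}\label{eq:flat}
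  \sup_{t\in\R}\abs{(\partial_t-i\omega)\beta(x,t)}
  =O(\abs{x-x_0}^N)\qquad\text{as }x\to x_0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $e=\sup e_\gamma$ and $\tilde e=\sup\tilde e_\gamma$. Either both are
$-\infty$ or both lie in $[-m,m]$. We claim that
\begin{equation}\label{eq:claim}
  e+\tilde e\le0 .
\end{equation}
Suppose not. For $\sigma>0$ put
\[
  W(\sigma)=\max_\gamma\big(e_\gamma-\sigma d(\gamma)\big),\qquad
  \tilde W(\sigma)=\max_\gamma\big(\tilde e_\gamma-\sigma d(\gamma)\big).
\]
The maxima exist by \eqref{eq:ext}. They are convex, hence continuous,
in $\sigma$. Their sum is at most $2m$ and tends to $e+\tilde e>0$ as
$\sigma\to0$. By the intermediate value theorem there is an open
interval of values of $\sigma$ on which
\[
  2\nu+2-\kappa<\frac{p(W+\tilde W)}\sigma<2\nu+2 .
\]
For these values Lemma~\ref{lem:propagate} applies, and
\begin{equation}\label{eq:window}
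  W+\tilde W>0,\qquad0<\varepsilon<\kappa\sigma .
\end{equation}
Since $d$ is injective, two different indices can tie for a maximum for
at most one $\sigma$. So we may fix $\sigma$ in the interval such that
$W$ is attained at a single index $\gamma_+$ and $\tilde W$ at a single
index $\gamma_-$. Let $N$ and $M$ be their first components.

Lemma~\ref{lem:propagate} and \eqref{eq:window} give
$\tau(R_\gamma)\le c_\gamma-\varepsilon$ for all $\gamma$. By
\eqref{eq:ODE},
\begin{equation}\label{eq:strict}
  \tau(\beta_\gamma)<c_\gamma\ \text{ if }\gamma\ne\gamma_+,\qquad
  \tau(\bar\beta_\gamma)<\tilde c_\gamma\ \text{ if }\gamma\ne\gamma_- .
\end{equation}
Put $H=\Pi_N\beta_{\gamma_+}$ and $K=\Pi_M\bar\beta_{\gamma_-}$. They
have compact spectra. We have
$\tau(\beta_{\gamma_+})=e_{\gamma_+}=c_{\gamma_+}$, and similarly for
$\gamma_-$. So \eqref{eq:ODE} gives
\begin{equation}\label{eq:HK}
  \tau(\beta_{\gamma_+}-H)<c_{\gamma_+}=\tau(H),\qquad
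  \tau(\bar\beta_{\gamma_-}-K)<\tilde c_{\gamma_-}=\tau(K).
\end{equation}

Now consider the index
\[
  \gamma=(j,q)=(2\nu+2,0)+(p+1)\gamma_++p\gamma_- ,
\]
for which $c_\gamma-\varepsilon=(p+1)\tau(H)+p\,\tau(K)$. The terms (i)
and (ii) of $R_\gamma$ have
$\tau\le c_\gamma-\kappa\sigma<c_\gamma-\varepsilon$. For a term (iii),
the last inequality in \eqref{eq:product} is strict unless $k=p$ and
$\mu=2\nu$. By \eqref{eq:strict}, the first is strict unless every
$\gamma_l$ equals $\gamma_+$ and every $\gamma_l'$ equals $\gamma_-$.
This leaves only $a_{p,2\nu}\beta_{\gamma_+}^{p+1}\bar\beta_{\gamma_-}^p$.
Using \eqref{eq:HK} in that term we get
\[
  \tau\big(R_\gamma-a_{p,2\nu}H^{p+1}K^p\big)<(p+1)\tau(H)+p\,\tau(K).
\]
Apply $\Pi_j$ and recall that $\Pi_jR_\gamma=0$. This gives the first
inequality in \eqref{eq:drop}. The same argument for $\bar R_\gamma$,
with $\gamma=(2\nu+2,0)+p\gamma_++(p+1)\gamma_-$, gives the second. This
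contradicts Corollary~\ref{cor:lower} and proves \eqref{eq:claim}.

Let $\omega=e$ if $e$ is finite, and $\omega=0$ otherwise. By
\eqref{eq:claim}, Lemma~\ref{lem:propagate} applies with $\sigma=0$,
$W=\omega$ and $\tilde W=-\omega$. Together with \eqref{eq:dz} it shows
that every $\partial_z^a\beta_\gamma$ has spectrum in $\{\omega\}$ at
$z=z_0$. A bounded function with spectrum in $\{\omega\}$ is
$e^{i\omega t}$ times a constant. So each
$(\partial_t-i\omega)\beta_\gamma$ vanishes to infinite order at
$z=z_0$, uniformly in $t$. Applying $\partial_t-i\omega$ to
\eqref{eq:expansion} now gives, for every $N$ and small $y$,
\[
  \abs{(\partial_t-i\omega)\beta}
  \le C_N\big(\abs{z-z_0}^N+\abs y^{N+1/2}\big).\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sect:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Let $x_0$ and $\omega$ be given by Proposition~\ref{prop:single}, and let
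$B$ be any ball containing $x_0$. Extend $\beta|_B$ to a strip by
Proposition~\ref{prop:analytic}. Put
$\tilde\beta(x,t)=\overline{\beta(x,\bar t)}$. Both functions are
bounded and holomorphic in $t$, and the equation
\[
  (\Box+m^2)\beta+\sum_{k=0}^pa_k\beta^{k+1}\tilde\beta^k=0
\]
persists in the strip. So does the equation with $\beta$ and
$\tilde\beta$ interchanged. Let $Z=(\partial_t-i\omega)\beta$ and
$\tilde Z=(\partial_t+i\omega)\tilde\beta$. Then
\[
  (\partial_t-i\omega)(\beta^{k+1}\tilde\beta^k)
  =(k+1)\beta^k\tilde\beta^kZ+k\beta^{k+1}\tilde\beta^{k-1}\tilde Z,
\]
and there is a symmetric identity for the other equation. It follows
that $\mathbf Z(x,s)=(Z,\tilde Z)(x,is)$ lies in $H^2_{loc}$ and
satisfies
\[
  \abs{(\Delta+\partial_s^2)\mathbf Z}\le C\abs{\mathbf Z}
  \qquad\text{in }B\times(-\delta,\delta).
\]
The functions $Z$ and $\tilde Z$ are bounded for $\abs{\Im t}\le\delta$.
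By \eqref{eq:flat} and the three lines theorem,
$\mathbf Z(x,s)=O(\abs{x-x_0}^{N/2})$ uniformly for $\abs s\le\delta/2$,
for every $N$. Strong unique continuation gives $\mathbf Z=0$. By
analyticity $Z=0$ in $B\times\R$. Since $B$ was arbitrary,
$\beta=e^{i\omega t}\beta(\cdot,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attraction}]
Let $\Psi_+$ be as in Proposition~\ref{prop:limit}. Let $\mathcal S$ be
the set of solitary states whose norm in $\E$ is at most
$\sup_t\norm{\Psi(t)}_\E$. By Propositions~\ref{prop:limit}
and~\ref{prop:Rellich} and Theorem~\ref{thm:rigidity}, every sequence
$t_j\to\infty$ has a subsequence along which $\Psi(t_j)-S(t_j)\Psi_+$
converges in $\dot\E$ to a point of $\mathcal S$. So the
$\dot\E$-distance from $\Psi(t)-S(t)\Psi_+$ to $\mathcal S$ tends to
zero. This is \eqref{eq:resolution}, with $\Phi(t)\in\mathcal S$.

The remainder $\Xi(t)=\Psi(t)-S(t)\Psi_+-\Phi(t)$ is bounded in $\E$. By
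\eqref{eq:low}, $Q_\delta\Xi(t)\to0$ in $\E$. By Bernstein's inequality,
$(1-Q_\delta)\Xi(t)$ and its gradient are $O(\delta^{n/2})$ in
$L^\infty$. Hence $\Xi(t)\to0$ in local energy. The same is true of
$S(t)\Psi_+$, and the last claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) Such a solution is bounded, and $\Psi(t_j)\to\Psi(0)$ for some
$t_j\to\infty$. The corresponding limit $\beta$ has the same initial
data as $u$, so $u=\beta$. Apply Proposition~\ref{prop:Rellich} and
Theorem~\ref{thm:rigidity}.

(2) The energy \eqref{eq:energy} controls $\norm\Psi_\E^2$, so the
solution is global and bounded. Every limit $\beta=e^{i\omega t}\phi$ is
real-valued, which forces $\omega\phi=0$. Thus $\phi$ is a stationary
solution, and
\[
  \langle(-\Delta+m^2+a_0)\phi,\phi\rangle
  +\sum_{k\ge1}\int a_k\abs\phi^{2k+2}dx=0 .
\]
Hence $\phi=0$, and the preceding proof applies with
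$\mathcal S=\{0\}$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:angle}]
We start with a fact about moments. \emph{If a non-zero complex
polynomial $f$ has at most $h$ distinct zeros outside $\{0,1\}$, then
$\int_0^1s^jf(s)\,ds\ne0$ for some $0\le j\le h$.} Let $T$ be the monic
polynomial with simple zeros at $0$, $1$ and the other zeros of $f$. For
$j\ge0$ we have $(s^jTf)'=T_jf$, where $T_j$ is a polynomial of degree
exactly $j+\deg T-1$. Also $\int_0^1T_jf\,ds=0$. Since
$\deg T-1\le h+1$, the $T_j$ together with $1,s,\dots,s^h$ span all
polynomials. If the fact failed, we would get $\int_0^1\abs f^2ds=0$.

Suppose now that $I_1(H,K)=I_2(H,K)=0$ with $H,K\ne0$. These are four
scalar equations. Each says that the integral over $(0,\alpha)$ of a
trigonometric polynomial of some degree $l$, multiplied by
$e^{\pm i(l+2)\theta}$, is zero. The integrands have no constant term.
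So the equations are polynomial in the Fourier coefficients of $H$ and
$K$ and in $e^{\pm i\alpha}$, with coefficients in $\mathbb Q(i)$ that do
not depend on $\alpha$.

The number $e^{i\alpha}$ is transcendental. If $e^{i\alpha'}$ is also
transcendental, there is a field automorphism of $\C$ that fixes
$\mathbb Q(i)$ and takes $e^{i\alpha}$ to $e^{i\alpha'}$. Applying it to
the Fourier coefficients gives a non-zero pair that solves the equations
for the angle $\alpha'$. We thus have non-zero solutions for a sequence
of angles $\alpha'\to0$, with the same $N$ and $M$.

Put $\theta=\alpha's$. For $j\ge1$ the space $\mathcal H_j$ has the basis
\[
  \cos(j\alpha's),\qquad\frac{\sin(j\alpha's)}{j\alpha'},
\]
which converges uniformly on $[0,1]$ to $1,s$. The space $\mathcal H_0$
has the basis $1$. Also
$(\alpha')^{-2\nu}\Theta_{\alpha'}(\alpha's)\to(s(1-s))^\nu$ uniformly on
$(0,1)$. Normalise the coordinates of $H$ and $K$ in these bases and
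pass to a subsequence. We obtain non-zero affine functions $X$ and $Y$
such that
\[
  \int_0^1(s(1-s))^\nu(XY)^p\,(XL_1+YL_2)\,ds=0
\]
for all affine functions $L_1$ and $L_2$.

If $X$ and $Y$ are proportional, this contradicts the fact above with
$f=(s(1-s))^\nu X^{2p+1}$ and $h=1$. Otherwise $XL_1+YL_2$ runs through
all polynomials of degree at most two, and we get a contradiction with
$f=(s(1-s))^\nu(XY)^p$ and $h=2$.
\end{proof}

\section{Concluding remark}

We have shown that one admissible corner makes every bounded solution of
\eqref{eq:KG} radiate until only a solitary wave is left near the
material. Several questions remain open.

First, countably many angles are not covered, among them the right
angle. Some restriction is needed in Lemma~\ref{lem:angle}. The identity
\[
  \Delta\big(y_1^2y_2^2(y_1+y_2)\big)=2(y_1+y_2)^3
\]
shows that the lemma fails for $\alpha=\pi/2$, $p=1$, $\nu=0$ and
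$H=K=\cos\theta+\sin\theta$. We do not know whether the theorems hold
for the cubic equation when $P$ is a square, a cube or a smooth domain.
Secondly, we have not excluded a slow drift of $\Phi(t)$ among the
solitary states. Nor have we excluded that the remainder in
\eqref{eq:resolution} keeps some energy at spatial frequencies tending
to zero. Finally, the proof needs a region where the equation is linear,
so it does not apply to translation-invariant nonlinearities.

\end{document}
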